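\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,fullpage,lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[theo]{Problem}

\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CS}{\mathcal S}
\newcommand{\CR}{\mathcal R}
\newcommand{\CW}{\mathcal W}
\newcommand{\NN}{\mathbb N}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\alt}{\operatorname{Alt}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\lab}{\operatorname{Label}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\ord}{{\operatorname{Can}}}
\newcommand{\can}{\operatorname{CL}}
\newcommand{\canSet}{\can_{\operatorname{Set}}}
\newcommand{\canObj}{\can_{\operatorname{Object}}}
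\newcommand{\scCode}{\operatorname{SC}_{\operatorname{Code}}}
\newcommand{\scFrame}{\operatorname{SC}_{\operatorname{Frame}}}
\renewcommand{\phi}{\varphi}
\newcommand{\problem}[3]{Compute a function $#1$ as follows.\\[2pt]
\begin{tabular}{@{}p{0.1\linewidth}@{}p{0.89\linewidth}@{}}
Input & #2\\ Output & #3\end{tabular}}
\newcommand{\algo}[1]{\smallskip\noindent\underline{An algorithm for $#1$:}}
\newcommand{\case}[1]{\item[\normalfont\itshape If #1:]}
\newcommand{\step}[1]{\par\smallskip\noindent(\textit{#1.})}

\begin{document}

\title{Canonizing combinatorial objects in time quasipolynomial in the ground set and polynomial in the size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute canonical labelings of combinatorial objects (hereditarily finite sets) of size $n$ over a ground set $V$ in time $2^{\polylog|V|}n^{\CO(1)}$. The previous bounds were $2^{\CO(|V|)}n^{\CO(1)}$, due to Schweitzer and Wiebking, and $n^{\polylog|V|}$, due to Wiebking. In our bound, $|V|$ can be replaced by the largest orbit size of the labeling cosets in the input.

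In particular, hypergraphs, explicitly given codes and explicitly given permutation groups can be canonized in time quasipolynomial in the number of points and polynomial in the number of hyperedges, codewords or group elements. For hypergraphs, such a bound was open even for isomorphism testing. The algorithm rewrites every large set, in an isomorphism-invariant way, as a nested system of small sets. It rests on a rank argument showing that a code with few words and highly symmetric marginals has a word that is determined by few of its letters.
\end{abstract}

\section{Introduction}

A canonical labeling numbers the vertices of a structure so that isomorphic structures become equal. For graphs, Babai showed that this can be done in quasipolynomial time \cite{Bab16,Bab19}. Hypergraphs, codes and explicitly listed permutation groups have two natural parameters: the number $|V|$ of vertices and the input size $n$, which may be exponential in $|V|$. Encoding such a structure as a graph disregards this distinction and gives a running time of $2^{\polylog n}$.

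One line of work keeps the dependence on $n$ polynomial and pays exponentially in $|V|$. Luks tested isomorphism of hypergraphs in time $2^{\CO(|V|)}$ \cite{Luk99}. Comparable bounds followed for codes \cite{BCGQ11}, permutation groups \cite{BCQ12} and hypergraphs with small color classes \cite{ADKT15}. Schweitzer and Wiebking \cite{SW19} subsumed these results and extended them to canonization. They introduced \emph{combinatorial objects}, which are hereditarily finite sets whose atoms are vertices and labeling cosets, and canonized them in time $2^{\CO(k)}n^{\CO(1)}$. Here $k\leq|V|$ is the largest orbit size of a given group.

A second line uses Babai's methods and gives up the polynomial dependence on $n$. Wiebking canonized combinatorial objects in time $n^{\polylog|V|}$ \cite{Wie20}. Independently, Neuen tested isomorphism of hypergraphs in time $n^{\polylog d}$ with respect to groups whose composition factors embed into $\sym(d)$ \cite{Neu22}. For graphs, a recent preprint of Hajiaghayi and JafariRaviz lowers the time for isomorphism testing to $n^{\CO(\log n)}$ \cite{HJ26}. None of these bounds is polynomial for hypergraphs with, say, $2^{\sqrt{|V|}}$ hyperedges.

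Schweitzer and Wiebking asked whether their bound can be lowered to $2^{\CO(|V|^{1-\varepsilon})}n^{\CO(1)}$. Whether hypergraph isomorphism can even be decided in time $2^{\polylog|V|}n^{\CO(1)}$ is listed as an open problem by Grohe and Neuen \cite{GN21}; see also \cite{Bab18}.

\paragraph*{Our Contribution}
We answer both questions affirmatively. Our main result (Theorem~\ref{theo:obj}) gives deterministic canonization algorithms for
\begin{itemize}
\item all combinatorial objects of size $n$ over $V$ in time $2^{\polylog|V|}n^{\CO(1)}$,
\item objects in time $2^{\polylog k}n^{\CO(1)}$, if all labeling cosets in the input have orbits of size at most $k$,
\item hypergraphs $(V,H)$ with color classes of size at most $k$ in time $2^{\polylog k}(|V|+|H|)^{\CO(1)}$,
\item codes of length $|V|$ with $m$ codewords in time $2^{\polylog|V|}m^{\CO(1)}$, and
\item permutation groups $\Delta\leq\sym(V)$, up to permutational isomorphism, in time $2^{\polylog|V|}|\Delta|^{\CO(1)}$.
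\end{itemize}
Thus canonization takes polynomial time as soon as the input size exceeds a fixed quasipolynomial in $|V|$. A bound polynomial in both parameters would put graph isomorphism into P.

We use Babai's algorithm only as a black box. Our algorithm runs in time $k^{\CO(\log k)}n^{\CO(1)}$ apart from calls that canonize strings of length $k^{\CO(1)}$. Together with \cite{HJ26}, this decides isomorphism of objects in time $k^{\CO(\log k)}n^{\CO(1)}$ (Corollary~\ref{cor:iso}). No other result here depends on that preprint.

In one respect the refined bound is less general than that of \cite{SW19}, whose parameter ignores the orbits of labeling cosets occurring as atoms. An atom with larger orbits costs us one additional coset intersection (Corollary~\ref{cor:atoms}). This does not affect the first item above, and hypergraphs, codes and permutation groups have no such atoms.

\paragraph*{Our Technique}
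Call an object narrow if all sets occurring in it are small. It may be large and deeply nested, and its subobjects may be shared. Known methods canonize a narrow object from the bottom up, at a quasipolynomial cost per subobject. These costs add and do not multiply. We therefore rewrite a large set $J$ as a narrow object whose atoms are the elements of $J$. We call this a \emph{scaffold} for $J$.

The main case is a code with $a$ columns and $m$ codewords. We can afford to inspect all sets of $d$ columns as long as $\binom ad$ is polynomial in $m$ and $a$. The codewords that are identified by $d$ of their letters then have an obvious scaffold. Our \emph{isolation theorem} (Theorem~\ref{theo:isol}) deals with the opposite situation. If no codeword is identified in this way, then the automorphism group of the $d$-wise marginals does not induce the alternating or the symmetric group on the columns. The marginals form a narrow object, so we can compute this group, and its structure tells us how to split the code. In the resulting recursion, a multiplicative cost is incurred only when the number of columns halves. Calls that keep all columns are paid for by a drop in the number of codewords.

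Sets of labeling cosets reduce to codes by a similar recursion. Here the extra ingredient is that cosets which look alike on a small window are all fixed by one large group.

\paragraph*{Organization of the Paper}
Section~\ref{sec:obj-def} recalls the framework of \cite{SW19} and defines scaffolds. Section~\ref{sec:narrow} canonizes narrow objects. Section~\ref{sec:isol} proves the isolation theorem. We construct scaffolds for codes and hypergraphs in Section~\ref{sec:hyper} and for sets of labeling cosets in Section~\ref{sec:sets}. Section~\ref{sec:obj} assembles the main theorem and its consequences.

\section{Preliminaries}

\paragraph{Set Theory}
We put $[t]=\{1,\ldots,t\}$ and $\binom{a}{\leq d}=\sum_{i\leq d}\binom ai$. Logarithms have base $2$. Maps are composed from left to right.

\paragraph{Group Theory}
The stabilizer of $y$ in $G$ is $G_y$. For $T\subseteq\Gamma$ we regard $\alt(T)$ as a subgroup of $\alt(\Gamma)$. Let $|\Gamma|\geq5$, $1\leq t\leq|\Gamma|/2$ and $e\geq1$. A \emph{Cameron group} is a group $P$ with $\alt(\Gamma)^e\leq P\leq\sym(\Gamma)\wr\sym(e)$, in its action on $\binom{\Gamma}{t}^e$. We need three known theorems.

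\begin{theo}[\cite{Cam81,Mar02,BLS87}]\label{theo:cameron}
There is a constant $c_0$ such that every primitive group of degree $b\geq2$ and order greater than $b^{c_0\log b}$ is permutationally isomorphic to a Cameron group. Such an isomorphism can be computed in polynomial time.
\end{theo}

\begin{theo}[Jordan, Liebeck; see {\cite[Theorem 5.2A]{DM96}}]\label{theo:jordan}
Let $|\Gamma|\geq20$ and $1\leq r\leq|\Gamma|/4$. If $K\leq\alt(\Gamma)$ has index less than $\binom{|\Gamma|}{r}$, then $\alt(\Gamma\setminus S)\leq K$ for some $K$-invariant set $S$ with $|S|<r$.
\end{theo}

\begin{theo}[{\cite[Unaffected Stabilizer Theorem]{Bab16}}]\label{theo:affected}
Let $G\leq\sym(\Omega)$ and let $\chi\colon G\to\alt(\Gamma)$ be an epimorphism with $|\Gamma|>\max\{8,2+\log|\Omega|\}$. Then $\chi(G_y)\neq\alt(\Gamma)$ for some $y\in\Omega$.
\end{theo}

\paragraph{Generating Sets and String Canonization}
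Groups and cosets are given by generators. Orders, membership, orbits, minimal block systems, pointwise stabilizers, and kernels and preimages of actions can be computed in polynomial time \cite{Ser03}. A permutation group on a set of integers has a polynomial-time computable generating set that depends only on the group \cite[Section 9]{SW19}. Whenever we make a choice for such a group, for example of a block system, we run a deterministic algorithm on this generating set. The choice then depends on the group alone.

Fix a representative of every orbit of every group $G\leq\sym([N])$ on the subsets of $[N]$. \emph{String canonization on $N$ positions} is the following task: given $G$ and $S\subseteq[N]$, return the representative $S^*$ of the orbit of $S$ and the coset $\{g\in G\mid S^g=S^*\}$.

\begin{theo}[\cite{Bab19}]\label{theo:string}
For a suitable choice of representatives, string canonization on $N$ positions can be performed in time $2^{\polylog N}$.
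\end{theo}

When we say that an algorithm \emph{uses string canonization}, each call counts as one step. Our proofs are valid for every choice of representatives.

\section{Combinatorial Objects and Scaffolds}\label{sec:obj-def}

The first three paragraphs summarize what we need from \cite{SW19}.

\paragraph{Labeling Cosets}
A \emph{labeling} of a set $V$ is a bijection $\rho\colon V\to[|V|]$, and $\lab(V)$ is the set of all labelings. A \emph{labeling coset} is a set $\Lambda=\Delta\rho$ with $\Delta\leq\sym(V)$. Its \emph{ordered group} $\Lambda^\ord=\rho^{-1}\Delta\rho$ does not depend on $\rho\in\Lambda$, and $\Lambda=\rho\Lambda^\ord$. We call $\Lambda$ \emph{$k$-bounded} if all orbits of $\Delta$ have size at most $k$.

\paragraph{Objects}
The \emph{objects} over a ground set $V$ are built from atoms by forming finite sets and tuples. An atom is an element of $V$ or a labeling coset of $V$. An object is stored as a directed acyclic graph with one node for each subobject. Its \emph{size} is the length of this encoding plus $|V|$. A bijection $\phi\colon V\to V'$ acts by $v^\phi=\phi(v)$, by $\Lambda^\phi=\phi^{-1}\Lambda$, and entrywise on sets and tuples. This defines isomorphisms and the group $\aut(\CX)$. Objects over $[|V|]$ are called \emph{ordered}. They carry a linear order $\prec$ that can be evaluated in polynomial time \cite[Section 3]{SW19}.

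\paragraph{Canonical Labelings}
A \emph{canonical labeling function} assigns a labeling coset $\can(\CX,\Lambda)$ to an object $\CX$ and a labeling coset $\Lambda$ over $V$, subject to the following conditions.
\begin{enumerate}[({CL}1)]
\item $\can(\CX^\phi,\Lambda^\phi)=\can(\CX,\Lambda)^\phi$ for all bijections $\phi\colon V\to V'$.
\item $\can(\CX,\Lambda)=\aut((\CX,\Lambda))\pi$ for some $\pi\in\Lambda$.
\end{enumerate}
The \emph{canonical form} is $(\CX,\Lambda)^\pi$. Two inputs are isomorphic exactly if their canonical forms are equal. The requirement $\pi\in\Lambda$ is not made in \cite{SW19}. It can always be met by multiplying the output on the right by the lexicographically least element of $\pi^{-1}\Lambda$.

\paragraph{Scaffolds}
The \emph{width} of an object is the largest cardinality of a set occurring in it. Tuples may have any length. Let $J$ be a finite set, whose elements we treat as atoms. A \emph{scaffold} for $J$ is an object over the ground set $J$ that has no labeling cosets as atoms and in which every element of $J$ occurs.

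Let $\CS$ be a scaffold for $Y$, and for each $y\in Y$ let $\CS_y$ be a scaffold for a set $J_y$. \emph{Substituting} $\CS_y$ for every atom $y$ of $\CS$ yields a scaffold for $\bigcup_yJ_y$. Its width is at most the largest width involved, and the number of nodes is at most the sum. \emph{Renaming} is the special case where each $\CS_y$ is an atom.

Our instances $I$ are built over a ground set $V$ and specify a set $J$. A function $\CS$ that returns a scaffold for $J$ is \emph{invariant} if
\[
\CS(I^\phi)=\CS(I)^\phi\quad\text{for all bijections }\phi\colon V\to V'.\tag{SC}
\]
In that case an automorphism of $I$ fixes $\CS(I)$. Conversely, a permutation of $V$ fixing $\CS(I)$ fixes its set of atoms $J$.

\section{Canonization of Narrow Objects}\label{sec:narrow}

The arguments of this section are known \cite{SW19,GNSW18,Wie20}. We include them because we have to keep track of orbit sizes.

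\begin{prob}\label{prob:set}
\problem{\canSet}{$(J,\Lambda)$, where $\Lambda$ is a labeling coset of $V$ and $J$ is a nonempty set of labeling cosets of $V$ that have the same ordered group.}{A labeling coset $\canSet(J,\Lambda)$ satisfying (CL1) and (CL2).}
\end{prob}

\begin{lem}\label{lem:reduce}
The canonization of $(\CX,\Lambda)$ reduces in polynomial time to instances $(J,\Lambda')$ of Problem~\ref{prob:set} with $\Lambda'\subseteq\Lambda$. In each of them, either $J$ consists of a single atom of $\CX$, or $J$ consists of subcosets of $\Lambda$ and $|J|$ is at most the maximum of $1$ and the width of $\CX$.
\end{lem}

\begin{proof}
Let $\Lambda=\Delta\rho$. We compute a canonical labeling $\Lambda_Y$ of $(Y,\Lambda)$ for all subobjects $Y$, from the bottom up. For a vertex $v$ we take the $\lambda\in\Lambda$ that minimize $\lambda(v)$. For a coset atom $Y$ we take $\canSet(\{Y\},\Lambda)$.

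Let $Y$ be a set. Divide its elements $Z$ into classes according to $Z^\lambda$, where $\lambda\in\Lambda_Z$, and sort the classes by $\prec$. Let $J_1,\ldots,J_s$ be the corresponding sets of cosets $\Lambda_Z$. The canonical form of $(Z,\Lambda)$ determines $\Lambda_Z^\ord$, so the cosets in $J_i$ have the same ordered group. For $Z,Z'$ in one class and $\delta\in\Delta$, conditions (CL1) and (CL2) show that $Z^\delta=Z'$ if and only if $\Lambda_Z^\delta=\Lambda_{Z'}$. Hence $\delta$ fixes $Y$ if and only if it fixes every $J_i$. Put $\Lambda_0=\Lambda$, $\Lambda_i=\canSet(J_i,\Lambda_{i-1})$ and $\Lambda_Y=\Lambda_s$. For a tuple $(Z_1,\ldots,Z_s)$ do the same with $J_i=\{\Lambda_{Z_i}\}$.
\end{proof}

\begin{lem}\label{lem:few}
If $\Lambda$ and all members of $J$ are $k$-bounded, then Problem~\ref{prob:set} can be solved in polynomial time using string canonization on at most $(k|J|)^2$ positions.
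\end{lem}

\begin{proof}
Let $\Theta$ be the common ordered group and $U=V\cup(V\times J)$. Let $\Lambda_U$ consist of the labelings $\mu$ of $U$ with $\mu|_V\in\Lambda$ and $\mu(v,Y)=\pi(Y)|V|+\lambda_Y(v)$, where $\pi\colon J\to[|J|]$ is any bijection and $\lambda_Y\in Y$ for $Y\in J$. This is a $k|J|$-bounded labeling coset with ordered group $G=\Lambda^\ord\times(\Theta\wr\sym(|J|))$.

Let $E=\{(v,(v,Y))\mid v\in V,Y\in J\}$. An automorphism of $\Lambda_U$ acts on $V$ as some $\delta\in\aut(\Lambda)$ and maps each $(v,Y)$ to $(v^{\sigma_Y},Y^{\sigma_Y})$, where $\sigma_Y\in\sym(V)$ and $Y\mapsto Y^{\sigma_Y}$ permutes $J$. All such maps occur. The map fixes $E$ exactly if all $\sigma_Y$ equal $\delta$. So restricting a canonical labeling of $(E,\Lambda_U)$ to $V$ solves the problem.

To canonize $(E,\Lambda_U)$, process the orbits $O$ of $G$ on $[|U|]^2$ in lexicographic order of their least elements. Each has size at most $(k|J|)^2$. If $\mu G'$ is the current subcoset of $\Lambda_U$, apply string canonization to $E^\mu\cap O$ and the action of $G'$ on the lexicographically ordered set $O$. Keep those labelings $\lambda$ for which $E^\lambda\cap O$ is the representative. This step does not depend on the choice of $\mu$, which gives (CL1). At the end we are left with all labelings in $\Lambda_U$ that map $E$ to one particular relation, which gives (CL2).
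\end{proof}

\begin{cor}\label{cor:narrow}
Let $\CX$ have width at most $s$, where $s\geq1$, and let $\Lambda$ and all coset atoms of $\CX$ be $k$-bounded. Then $(\CX,\Lambda)$ can be canonized in polynomial time using string canonization on at most $(ks)^2$ positions.
\end{cor}

\section{Isolation of Codewords}\label{sec:isol}

We begin with a consequence of Theorems~\ref{theo:jordan} and~\ref{theo:affected}. It provides group elements that act only locally.

\begin{lem}[Supports]\label{lem:local}
Let $G$ act on a set $\Sigma$ with $|\Sigma|\geq2$, and let $\chi\colon G\to\alt(\Gamma)$ be an epimorphism with $|\Gamma|\geq20\log|\Sigma|$.
\begin{enumerate}[(1)]
\item For each $y\in\Sigma$ there is a unique $\chi(G_y)$-invariant set $\supp(y)\subseteq\Gamma$ of size at most $\log|\Sigma|$ with $\alt(\Gamma\setminus\supp(y))\leq\chi(G_y)$. It satisfies $\supp(y^g)=\supp(y)^{\chi(g)}$.
\item For $T\subseteq\Gamma$, let $L_T$ be the group of all $g\in\chi^{-1}(\alt(T))$ that fix every $y$ with $\supp(y)\cap T=\emptyset$. If $|T|\geq5$, then $\chi(L_T)=\alt(T)$.
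\end{enumerate}
\end{lem}

\begin{proof}
Let $r=\lfloor\log|\Sigma|\rfloor+1\leq|\Gamma|/10$. The index of $\chi(G_y)$ is at most $|\Sigma|<2^r\leq\binom{|\Gamma|}{r}$, so Theorem~\ref{theo:jordan} gives the set. It is the complement of the only orbit of length greater than $|\Gamma|/2$. This proves (1).

For (2), let $U\subseteq\Gamma\setminus T$ be a support, and let $\Sigma_U$ be the set of points with support $U$. The group $\chi^{-1}(\alt(\Gamma\setminus U))$ acts on $\Sigma_U$, and all its point stabilizers map onto $\alt(\Gamma\setminus U)$. The kernel of this action maps onto $\alt(\Gamma\setminus U)$ as well. Otherwise its image would be trivial, so $\chi$ would factor through the action on $\Sigma_U$, contradicting Theorem~\ref{theo:affected}.

Hence the pointwise stabilizer $M_U$ of $\Sigma_U$ in $\chi^{-1}(\alt(T))$ is a normal subgroup with image $\alt(T)$. The intersection of two normal subgroups with this image contains their commutator. Since $\alt(T)$ is perfect, it again has this image. Finally, $L_T$ is the intersection of all the $M_U$.
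\end{proof}

A \emph{code} $(\Sigma,A,H)$ consists of a set $\Sigma$ of \emph{letters}, a partition $A$ of $\Sigma$ into \emph{columns}, and a set $H$ of \emph{codewords}. A codeword $x\subseteq\Sigma$ contains exactly one letter $x_\gamma$ of each column $\gamma$. For $R\subseteq A$, we call $x|_R=\{x_\gamma\mid\gamma\in R\}$ a \emph{pattern} on $R$, and $H|_R$ is the code formed by these patterns. For $y\subseteq\Sigma$ put $H_y=\{x\in H\mid y\subseteq x\}$. The numbers $|H_y|$ are the \emph{marginals} of $H$. A set $R$ \emph{isolates} $x$ if $H_{x|_R}=\{x\}$.

\begin{theo}[Isolation]\label{theo:isol}
Let $(\Sigma,A,H)$ be a code with $m\geq1$ codewords and $a\geq20\log|\Sigma|$ columns. Let $w=\lfloor a/11\rfloor$, and let $r$ be an integer with $1\leq r\leq w/2$ and $\binom wr>m$. Suppose that $G\leq\sym(\Sigma)$ permutes the columns, induces at least $\alt(A)$ on them, and satisfies $|H_y|=|H_{y^g}|$ whenever $g\in G$ and $|y|\leq10r$. Then some codeword is isolated by at most $21r$ columns.
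\end{theo}

The group $G$ is not assumed to preserve $H$. The second step below adapts the rank argument behind the lower bounds of Rao for orthogonal arrays \cite{Rao47} and of Ray-Chaudhuri and Wilson for designs \cite{RW75}.

\begin{proof}
We may assume that $G$ induces exactly $\alt(A)$. Apply Lemma~\ref{lem:local} with $\Gamma=A$. Supports have size at most $a/20$, and $a\geq22r$. Fix $x\in H$ for the first two steps.

\step{Step 1} \emph{There is a set $B\subseteq A$ with $|B|<2r$ such that $\supp(x_\gamma)\subseteq B\cup\{\gamma\}$ for all $\gamma\notin B$.}

For $R\subseteq A$ let $U(R)=\bigl(\bigcup_{\gamma\in R}\supp(x_\gamma)\bigr)\setminus R$. Start with $R=\emptyset$. As long as $|U(R)|<r$ and the set $B=R\cup U(R)$ fails the condition for some $\gamma\notin B$, add $\gamma$ to $R$. Each time, $U(R)$ keeps its elements and gains between $1$ and $a/20$ new ones. Thus $|R|\leq|U(R)|$. If the process stops with $|U(R)|<r$, we are done.

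Otherwise it stops with $|R|\leq r$ and $r\leq u<r+a/20\leq(a-r)/2$, where $u=|U(R)|$. The elements of $G$ that fix each column of $R$ map $U(R)$ to every $u$-subset of $A\setminus R$. They map $x|_R$ to patterns on $R$, because they preserve marginals. The image of $U(R)$ can be read off from the image of $x|_R$. Therefore
\[
m\geq|H|_R|\geq\binom{a-r}{u}\geq\binom{a-r}{r}\geq\binom wr,
\]
a contradiction.

\step{Step 2} \emph{There is a set $E_x\subseteq A$ with $|E_x|<7r$ such that $L_T$ fixes the set $x|_T$ for every $5$-set $T\subseteq A\setminus E_x$.}

Call a $5$-set $T\subseteq A\setminus B$ \emph{active} if $L_T$ moves $x|_T$. If a maximal family of disjoint active sets has fewer than $r$ members, we let $E_x$ be the union of $B$ and these members. So suppose that $T_1,\ldots,T_r$ are disjoint active sets. As $7r+5w\leq a$, there are disjoint $5$-sets $U_1,\ldots,U_w$ that avoid $B$ and all $T_i$.

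For all $i,j$ there is an element $g_{ij}\in L_{T_i\cup U_j}$ with $x^{g_{ij}}|_{U_j}\neq x|_{U_j}$. Indeed, choose $h\in L_{T_i\cup U_j}$ mapping $T_i$ onto $U_j$, and choose $\ell\in L_{T_i}\leq L_{T_i\cup U_j}$ moving $x|_{T_i}$. Then $x^h$ and $x^{\ell h}$ differ on $U_j$, so one of $h$ and $\ell h$ will do.

Call a letter in a column $\gamma\notin B$ \emph{tame} if its support lies in $B\cup\{\gamma\}$. By Step~1, all letters of $x$ outside $B$ are tame. If $S\cap B=\emptyset$, then $L_S$ maps tame letters to tame letters and fixes the tame letters in all columns outside $S$. For $I=\{j_1<\dots<j_r\}\subseteq[w]$ put $g_I=g_{1j_1}\cdots g_{rj_r}$. The sets $T_i\cup U_{j_i}$ are disjoint, so on tame letters the factors do not interfere. Consequently,
\begin{equation}\label{eq:shatter}
x^{g_I}|_{U_j}\neq x|_{U_j}\quad\Longleftrightarrow\quad j\in I.
\end{equation}

For a transversal $z$ of the columns, let $p_I(z)=1$ if $z|_{U_j}\neq x|_{U_j}$ for all $j\in I$, and let $p_I(z)=0$ otherwise. Since $\binom wr>m$, some nontrivial real combination $p=\sum_{|I|=r}c_Ip_I$ vanishes on $H$. Each product $p_Ip_{I'}$ depends on at most $10r$ columns. So $p^2$ is a linear combination of indicator functions of events $y\subseteq z$ with $|y|\leq10r$. The assumption on the marginals now gives
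\[
\sum_{z\in H}p(z^g)^2=\sum_{z\in H}p(z)^2=0\qquad\text{for all }g\in G.
\]
In particular $p(x^{g_I})=0$. But $p(x^{g_I})=c_I$ by \eqref{eq:shatter}. Hence all $c_I$ vanish, a contradiction.

\step{Step 3} Let $x,z\in H$ agree in some column $\gamma\notin E_x\cup E_z$. Then they agree in every column $\gamma'\notin E_x\cup E_z$. To see this, choose a $5$-set $T\supseteq\{\gamma,\gamma'\}$ avoiding $E_x\cup E_z$, and choose $\ell\in L_T$ mapping $\gamma$ to $\gamma'$. By Step~2, $x_{\gamma'}=x_\gamma^\ell=z_\gamma^\ell=z_{\gamma'}$.

Now fix $x$, and let $R$ consist of $E_x$ and $7r$ further columns. Every $z\in H_{x|_R}$ agrees with $x$ in a column outside $E_x\cup E_z$. Hence the set $D_z$ of columns where $z$ differs from $x$ is contained in $E_z$. Choose $z\in H_{x|_R}$ with $|D_z|$ maximum. If $z'\in H$ agrees with $z$ on $R\cup D_z$, then $z'\in H_{x|_R}$ and $D_{z'}\supseteq D_z$. So $D_{z'}=D_z$, and therefore $z'=z$. Thus $R\cup D_z$ isolates $z$, and $|R\cup D_z|<21r$.
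\end{proof}

\section{Scaffolds for Codes and Hypergraphs}\label{sec:hyper}

\begin{prob}\label{prob:code}
\problem{\scCode}{A code $(\Sigma,A,H)$.}{A scaffold for $H$, satisfying (SC) for bijections of $\Sigma$.}
\end{prob}

\begin{lem}\label{lem:code}
For codes with $s\geq2$ letters and $m\geq1$ codewords, Problem~\ref{prob:code} can be solved with width at most $s^2$ in time $s^{\CO(\log s)}m^{\CO(1)}$, using string canonization on $s^{\CO(1)}$ positions.
\end{lem}

\paragraph{Intuition for the Code Algorithm}
We remove isolated codewords until Theorem~\ref{theo:isol} gives us a group on the columns that does not contain the alternating group. The interesting case is that this group preserves a cover of the $a$ columns by at most $a/2$ windows of size at most $a/2$. A pattern on a window is light if few codewords contain it. We recurse on the codewords that contain a given light pattern, and this is cheap because there are so few of them. On the other hand, each window carries only few heavy patterns. So the remaining codewords form a code over a small alphabet whose columns are the windows.

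\paragraph{Comparison to Previous Algorithms}
Grouping codewords by their restriction to a window is the bundling technique of \cite{ADKT15,SW19}, and families of such partitions are used in \cite{Wie20}. Sharing subproblems that are indexed by subsets goes back to Luks \cite{Luk99}. Babai breaks the symmetry of a hypergraph with $m$ edges by considering $\CO(\log m)$ vertices at a time \cite{Bab16}, which in our setting would cost $a^{\CO(\log m)}$. Theorem~\ref{theo:isol} lets us stop as soon as the number of sets of columns reaches a fixed power of $am$.

\paragraph{Detailed Description of the Code Algorithm}
We first extract the required covers.

\begin{lem}\label{lem:cover}
Let $G\leq\sym([a])$ be a transitive group with $\alt([a])\not\leq G$ and $|G|>a^{c_0\log a}$. In polynomial time one can find a $G$-invariant family of at most $a/2$ nonempty sets of size at most $a/2$ that covers $[a]$.
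\end{lem}

\begin{proof}
If $G$ is imprimitive, take a nontrivial block system. Otherwise $G$ is a Cameron group on $\binom\Gamma t^e$ with $(t,e)\neq(1,1)$. For $i\in[e]$ and $\gamma\in\Gamma$, take the set of all $(S_1,\ldots,S_e)$ with $\gamma\in S_i$. It has size $at/|\Gamma|\leq a/2$. There are $e|\Gamma|$ such sets, and $e|\Gamma|\leq a/2$ because $|\Gamma|\geq5$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Within each call, $a$ and $m$ denote the current numbers of columns and codewords. We need three preparations.

\step{Depth} Let $w=\lfloor a/11\rfloor$. If $a\geq20\log|\Sigma|$ and some integer $r$ with $1\leq r\leq w/2$ satisfies $\binom wr>m$, put $d=21r$ for the least such $r$. Otherwise put $d=a$. We claim that
\begin{equation}\label{eq:depth}
\binom{a}{\leq d}\leq(|\Sigma|m)^{\CO(1)}.
\end{equation}
In the first case we have $a\leq16w$, $w/r\geq2$ and $(w/r)^r\leq\binom wr\leq w\binom w{r-1}\leq wm$. Hence
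\[
\binom a{\leq21r}\leq\Bigl(\frac{3a}{21r}\Bigr)^{21r}\leq\Bigl(\frac{3w}{r}\Bigr)^{21r}\leq\Bigl(\frac wr\Bigr)^{63r}\leq(wm)^{63}.
\]
In the second case, either $2^a\leq|\Sigma|^{20}$, or $m\geq\binom{w}{\lfloor w/2\rfloor}\geq2^w/(w+1)$ and so $2^a\leq2^{10}((w+1)m)^{11}$.

\step{Pattern scaffolds} Let $\CR$ be a family of sets of columns that contains $\emptyset$, and in which each nonempty member arises from another member by adding one column. Let $y$ be a pattern on a member of $\CR$. If $H_y=\{x\}$, let $N_y$ be the atom $x$. Otherwise let $N_y$ be the set of all $N_{y'}$, where $y'$ is a pattern on a member of $\CR$ that extends $y$ by one letter. Then $N(\CR):=N_\emptyset$ is a scaffold for the codewords isolated by some member of $\CR$. It has width at most $|\Sigma|$ and at most $|\CR|m$ nodes.

\step{Marginals} For a pattern $y$ with $|y|\leq d$, define
\[
M_y=\bigl(y,\;|H_y|,\;\{M_{y'}\mid y'\supset y\text{ is a pattern with }|y'|=|y|+1\leq d\}\bigr),
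\]
where the number $|H_y|$ is written as a tuple of that many empty sets. The object $(A,M_\emptyset)$ over $\Sigma$ has width at most $|\Sigma|$, and it has size $(|\Sigma|m)^{\CO(1)}$ by \eqref{eq:depth}. Its automorphisms permute the columns and preserve $|H_y|$ for all $|y|\leq d$.

In the algorithm, recursive calls on empty codes are omitted and replaced by $\emptyset$.

\algo{\scCode(\Sigma,A,H)}
\begin{description}
\case{$m\leq1$} Return $H$.
\case{some codeword is isolated by at most $d$ columns}\ \\
Let $H'$ be the set of codewords that are not isolated by at most $d$ columns.\\
Return the pair consisting of $N(\{R\subseteq A\mid|R|\leq d\})$ and a recursively computed scaffold for $H'$.
\end{description}
Otherwise, canonize $((A,M_\emptyset),\lab(\Sigma))$ using Corollary~\ref{cor:narrow}. Each resulting labeling orders the columns by their least labels. These orders form a labeling coset $\bar\Lambda$ of $A$. Let $G=\bar\Lambda^\ord$ and $\rho\in\bar\Lambda$. \emph{(No codeword is isolated, so $d<a$. By Theorem~\ref{theo:isol}, $G$ does not contain $\alt([a])$.)}
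\begin{description}
\case{$G$ is intransitive}\ \\
Let $A_1$ be the preimage under $\rho$ of the orbit of $1$, and let $A_2=A\setminus A_1$.\\
Recursively compute a scaffold for $H|_{A_1}$.\\
For each atom $y$, substitute a recursively computed scaffold for $H_y|_{A_2}$, with its atoms $z$ renamed to $y\cup z$. Return the result.
\case{$G$ is transitive and $|G|\leq a^{c_0\log a}$}\ \\
Return $N(\CR)$ for $\CR=\{\lambda^{-1}([i])\mid\lambda\in\bar\Lambda,\ 0\leq i\leq a\}$.
\case{$G$ is transitive and $|G|>a^{c_0\log a}$}\ \\
Let $\CW$ be the preimage under $\rho$ of the cover from Lemma~\ref{lem:cover}.\\
Call a pattern $y$ on a window $W\in\CW$ \emph{light} if $|H_y|\leq m/(2a)$, and \emph{heavy} otherwise.\\
For each $W\in\CW$, recursively compute a scaffold for the code of light patterns on $W$. For each atom $y$, substitute a recursively computed scaffold for $H_y$. Call the result $\CS_W$.\\
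Let $H^*$ be the set of all $x\in H$ such that $x|_W$ is heavy for every $W\in\CW$.\\
Form a new code with one column for each $W\in\CW$, consisting of the heavy patterns on $W$, and with the codewords $\{x|_W\mid W\in\CW\}$ for $x\in H^*$.\\
Recursively compute a scaffold for it, and rename its atoms to the corresponding $x\in H^*$. Call the result $\CS^*$. \emph{(As $\CW$ covers $A$, the codeword $x$ is unique.)}\\
Return $(\{\CS_W\mid W\in\CW\},\CS^*)$.
\end{description}

\step{Correctness and SC} In each case every codeword occurs in the output. The coset $\bar\Lambda$ is isomorphism invariant by (CL1). All further choices are made for the ordered group $G$. They are $G$-invariant, so their preimages do not depend on $\rho\in\bar\Lambda$. Property (SC) follows by induction.

\step{Width} The number of columns never increases. A window has fewer than $2a$ heavy patterns, so a newly formed code has at most $a^2$ letters. Hence every code in the recursion has at most $s^2$ letters, and every set that we form has at most $s^2$ elements.

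\step{Running time} Give a call the potential $\Phi=F(a)m^2$, where $F(a)=a^{3+\log a}$. We show that the potentials of its direct recursive calls sum to at most $\Phi-1$.

This is clear when isolated codewords are removed. In the intransitive case the sum is at most $(F(|A_1|)+F(|A_2|))m^2$. This is at most $\Phi-2$, because $F(a)/a^2$ is nondecreasing and at least $1$.

In the last case there are at most $a$ calls with at most $a/2$ columns and at most $m$ codewords each. Moreover, the sets $H_y$ for the patterns on one window partition $H$, so
\[
\sum_{y\text{ light}}|H_y|^2\leq|\CW|\cdot m\cdot\frac{m}{2a}\leq\frac{m^2}{4}.
\]
Since $F(a/2)=F(a)/(4a^2)$, the sum of the potentials is at most $\Phi/(4a)+\Phi/4\leq\Phi-1$.

Thus there are at most $s^{\CO(\log s)}m^2$ calls. The number of codewords never increases. By \eqref{eq:depth} and Corollary~\ref{cor:narrow}, each call takes time $s^{\CO(\log s)}m^{\CO(1)}$ outside the recursion, using string canonization on $s^{\CO(1)}$ positions.
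\end{proof}

A hypergraph on $V$ is a code with the columns $\{v\}\times\{0,1\}$ for $v\in V$. This gives the following.

\begin{cor}\label{cor:hyperscaffold}
For hypergraphs $(V,H)$, an invariant scaffold for $H$ of width at most $4|V|^2$ can be computed in time $|V|^{\CO(\log|V|)}|H|^{\CO(1)}$, using string canonization on $|V|^{\CO(1)}$ positions.
\end{cor}

\section{Scaffolds for Sets of Labeling Cosets}\label{sec:sets}

The recursion has to restrict labeling cosets to parts of their range, so we work with their inverses. Let $\Theta$ be a permutation group on a finite set $D\subseteq\NN$. A \emph{$\Theta$-frame} is a set $x=\Theta f$, where $f\colon D\to V$ is injective. For $D'\subseteq D$ put $x|_{D'}=\{f|_{D'}\mid f\in x\}$. If $D'$ is $\Theta$-invariant, this is a frame for the group induced on $D'$. A bijection $\phi\colon V\to V'$ maps $x$ to $x\phi$. Frames are stored by a representative, and equality is a membership test.

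\begin{prob}\label{prob:frame}
\problem{\scFrame}{$(\Theta,C,A,J)$, where $C,A\subseteq\NN$ are disjoint, $\Theta\leq\sym(C\cup A)$ leaves both sets invariant, and $J$ is a set of $\Theta$-frames such that\newline
(C) $x|_C$ is the same for all $x\in J$, and\newline
(K) for each orbit $O\subseteq A$, the union of all $f(O)$ with $f\in x\in J$ has at most $k$ elements.}{A scaffold for $J$, satisfying (SC) for bijections of $V$.}
\end{prob}

\begin{lem}\label{lem:frame}
For $k\geq2$, Problem~\ref{prob:frame} can be solved with width $k^{\CO(1)}$ in time $k^{\CO(\log k)}(|V|+|J|)^{\CO(1)}$, using string canonization on $k^{\CO(1)}$ positions.
\end{lem}

\paragraph{Intuition for the Frame Algorithm}
As in \cite{SW19}, the set $C$ is the part on which the frames already agree, and we make progress by shrinking the orbits on $A$. Passing to a subgroup with smaller orbits is affordable unless we meet a large alternating quotient. In that case we look at the frames through a small window. Rare views are handled by recursion, and frequent views form a small ground set for Corollary~\ref{cor:hyperscaffold}. What remains are frames that have the same views. For these we can pass to the kernel of the alternating quotient without branching, because all cosets of the kernel lead to the same scaffold.

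\paragraph{Detailed Description of the Frame Algorithm}
The first lemma is the usual reduction in the style of Luks \cite{Luk82,Bab16}.

\begin{lem}\label{lem:luks}
There is a constant $c_1$ such that, for a group $\Theta$ acting transitively on a set $A$ of size $a\geq2$, one of the following can be computed in polynomial time.
\begin{enumerate}[(1)]
\item An integer $2\leq b\leq a$ and a chain $\Theta=\Theta_0\geq\dots\geq\Theta_b$ with consecutive indices at most $a$ and total index at most $b^{c_1\log a}$, such that the orbits of $\Theta_b$ on $A$ have size at most $a/b$.
\item A subgroup $\Psi$ of index at most $a$ and an epimorphism $\chi\colon\Psi\to\alt(\Gamma)$, where $\Gamma=[|\Gamma|]$ and $20\log a\leq|\Gamma|\leq a$, such that $\chi(\Psi_v)\neq\alt(\Gamma)$ for all $v\in A$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a system of $b\geq2$ blocks, possibly singletons, on which $\Theta$ induces a primitive group $P$. Let $c_1=\max\{c_0,21\}$. If $|P|\leq b^{c_1\log a}$, stabilize the blocks one after another to obtain (1).

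Otherwise $P$ is a Cameron group on $\binom\Gamma t^e$. We have $|\Gamma|^e\leq b$ and $e\leq\log b$, so $|P|\leq|\Gamma|^{|\Gamma|e}e^e\leq b^{|\Gamma|+\log b}$. This forces $|\Gamma|\geq20\log a$. Let $\Psi$ be the preimage of $\alt(\Gamma)^e$, and let $\chi$ be the projection to the first factor. The index of $\Psi$ is at most $(2e)^e\leq|\Gamma|^e\leq a$. Each group $\chi(\Psi_v)$ stabilizes a $t$-subset of $\Gamma$.
\end{proof}

Suppose that $\Theta\leq\sym(C\cup A)$ is transitive on $A$ and that outcome (2) occurs. Apply Lemma~\ref{lem:local} to the action of $\Psi$ on $A$, and define
\[
W_\gamma=\{v\in A\mid\gamma\in\supp(v)\},\qquad W=W_1\cup\dots\cup W_5,\qquad N=\ker\chi.
\]
The group $\Psi$ permutes the sets $W_\gamma$ according to $\chi$. All supports are nonempty and have size at most $\log a\leq|\Gamma|/20$. Hence the $W_\gamma$ cover $A$ and have size at most $a/20$. They are pairwise distinct, since $\alt(\Gamma)$ is $2$-transitive. In particular, $|W|\leq a/4$, and the orbits of $N$ on $A$ have size at most $a/20$.

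For an injection $f\colon C\cup A\to V$, let $\beta_f$ be the map $\gamma\mapsto f(W_\gamma)$ on $\Gamma$. Then $\beta_{\psi f}=\chi(\psi)\beta_f$ for $\psi\in\Psi$. For a $\Psi$-frame $x$, put $B_x=\{\beta_f\mid f\in x\}$. For $\beta\in B_x$, the set $x_\beta=\{f\in x\mid\beta_f=\beta\}$ is an $N$-frame.

\begin{lem}[Equal views]\label{lem:views}
Let $P$ be a set of $\Psi$-frames that all have the same restriction to $C\cup W$. Then $B_x$ takes at most two values on $P$. If $P'$ is the set of all $x\in P$ with a given value $B_x=B$, then the following hold.
\begin{enumerate}[(1)]
\item For each $\beta\in B$, the frames $x_\beta$ with $x\in P'$ have the same restriction to $C$.
\item For all $\beta,\beta'\in B$ there is a $\sigma\in\sym(V)$ such that $x_\beta\sigma=x_{\beta'}$ for all $x\in P'$.
\end{enumerate}
\end{lem}

\begin{proof}
For $f\in x$, the image of $\beta_f$ is $\{h(W_1)\mid h\in x\}$. This family is the same for all $x\in P$. The set $B_x$ is one of the two $\alt(\Gamma)$-orbits of bijections from $\Gamma$ onto it.

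(1) Let $K$ be the pointwise stabilizer of $C$ in $\Psi$. It is normal, so $\chi(K)$ is $\alt(\Gamma)$ or trivial. In the first case $\Psi=KN$, and so $x_\beta|_C=x|_C$ for all $x\in P'$.

In the second case, let $x,z\in P'$, $f\in x_\beta$ and $h\in z_\beta$. Choose $\psi\in\Psi$ such that $h$ and $\psi f$ agree on $C$. It suffices to show that $\psi\in N$. For every $\eta\in\Psi$ there is an $\eta'\in\Psi$ such that $\eta h$ and $\eta'f$ agree on $C\cup W$. Comparing them on $C$ gives $\eta\psi\eta'^{-1}\in K$, and hence $\chi(\eta')=\chi(\eta)\chi(\psi)$. Comparing the images of $W_1$ and using $\beta_h=\beta_f$ gives $1^{\chi(\eta)}=1^{\chi(\eta')}$. So $\chi(\psi)$ fixes $1^{\chi(\eta)}$. As $\eta$ was arbitrary, $\chi(\psi)$ is the identity.

(2) For $\psi\in\Psi$ and an injection $f$, let $\psi^f\in\sym(V)$ be the permutation that satisfies $f\psi^f=\psi f$ and fixes all points outside the image of $f$. It fixes the frame $\Psi f$.

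Let $L=L_{\{1,\ldots,5\}}$ be the group from Lemma~\ref{lem:local}. It moves only points of $C\cup W$. So for $\psi\in L$, the permutation $\psi^f$ depends only on $\psi$ and $f|_{C\cup W}$. It follows that the group
\[
D_P=\langle\psi^f\mid\psi\in L,\ f\in x\rangle
\]
is the same for all $x\in P$, and therefore fixes every $x\in P$. Let $D$ be the normal closure of $L$ in $\Psi$. Since $\psi^{\eta f}=(\eta^{-1}\psi\eta)^f$, we have $D_P=\{\delta^f\mid\delta\in D\}$ for any $f\in x\in P$. Since $\chi(L)$ is nontrivial, $\chi(D)=\alt(\Gamma)$.

Now choose $x\in P'$, $f\in x_\beta$ and $\delta\in D$ with $\chi(\delta)\beta=\beta'$, and put $\sigma=\delta^f$. Then $\sigma$ maps $\beta(\gamma)=f(W_\gamma)$ to $(\delta f)(W_\gamma)=\beta'(\gamma)$ for every $\gamma$. It also fixes every $z\in P'$. Hence it maps $z_\beta$ to $z_{\beta'}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
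Let $a=|A|$ and $m=|J|$. We use the following operation. To \emph{split} $J$ along a subgroup $\Psi\leq\Theta$ of index $q$, decompose each member of $J$ into $q$ frames of $\Psi$, and group these $qm$ frames by their restriction to $C$. By (C), this gives at most $q$ \emph{parts}, each satisfying (C). Given scaffolds for the parts, form the set of these scaffolds and rename each $\Psi$-frame to the $\Theta$-frame containing it. The result is a scaffold for $J$.

As before, calls on empty sets are omitted. Groups are tacitly restricted to the current domain.

\algo{\scFrame(\Theta,C,A,J)}
\begin{description}
\case{$m\leq1$ or $a\leq1$} Return $J$.
\case{$\Theta$ is intransitive on $A$}\ \\
Let $A_1$ be the orbit of the least element of $A$, and let $A_2=A\setminus A_1$.\\
Compute $\scFrame(\Theta,C,A_1,\{x|_{C\cup A_1}\mid x\in J\})$.\\
For each atom $y$, substitute $\scFrame(\Theta,C\cup A_1,A_2,\{x\in J\mid x|_{C\cup A_1}=y\})$. Return the result.
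\case{$\Theta$ is transitive on $A$ and Lemma~\ref{lem:luks} has outcome (1)}\ \\
Split $J$ along $\Theta_1$, split each part along $\Theta_2$, and so on.\\
Compute $\scFrame(\Theta_b,C,A,P)$ for each final part $P$. Return the resulting scaffold for $J$.
\case{$\Theta$ is transitive on $A$ and Lemma~\ref{lem:luks} has outcome (2)}\ \\
Split $J$ along $\Psi$. Treat each part $P$ as described next, and return the resulting scaffold for $J$.

Let $\Psi_0\leq\Psi$ be the subgroup fixing $1,\ldots,5\in\Gamma$. It has index at most $a^5$ and preserves $W$. For $x\in P$, the set $x|_{C\cup W}$ is therefore a union of at most $a^5$ frames of $\Psi_0$, which we call the \emph{views} of $x$. Let $P_y$ be the set of all $x\in P$ that have the view $y$. Call $y$ \emph{light} if $|P_y|\leq|P|/(4a^7)$, and \emph{heavy} otherwise.
\begin{enumerate}[(a)]
\item Group the light views by their restriction to $C$. There are at most $a^5$ groups $Y$. Form the set of the scaffolds $\scFrame(\Psi_0,C,W,Y)$. For each atom $y$, substitute $\scFrame(\Psi,C,A,P_y)$.
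\item There are at most $4a^{12}$ heavy views. Take them as the vertices of a hypergraph, whose hyperedges are the sets of views of those $x\in P$ that have only heavy views. Compute a scaffold for the hyperedges using Corollary~\ref{cor:hyperscaffold}.
\item For each hyperedge, apply Lemma~\ref{lem:views} to the frames having exactly this set of views. For each of the at most two classes $P'$, choose any $\beta\in B$, compute $\scFrame(N,C,A,\{x_\beta\mid x\in P'\})$, and rename $x_\beta$ to $x$. Substitute the set of these at most two scaffolds for the hyperedge in (b).
\end{enumerate}
The scaffold for $P$ is the pair formed by the results of (a) and (c).
\end{description}

\step{Correctness} Condition (K) passes to all recursive calls, because orbits only shrink and no new images appear. Condition (C) holds by construction, and in (c) it holds by Lemma~\ref{lem:views}(1). In the last case, a frame of $P$ occurs in (a) if it has a light view, and in (c) otherwise. So the output is a scaffold for $J$.

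\step{SC} Apart from the choice of $\beta$, all choices concern only the ordered data $\Theta$, $C$ and $A$. Suppose that $\beta'$ is chosen instead of $\beta$. By Lemma~\ref{lem:views}(2), the recursive instance is replaced by its image under a permutation $\sigma$ that maps $x_\beta$ to $x_{\beta'}$ for all $x\in P'$. By (SC) for the recursive call, its scaffold changes only by this replacement of atoms. After renaming, we obtain the same scaffold for $P'$. Thus the choice is irrelevant, and (SC) follows by induction.

\step{Width} If $a=0$, then $m\leq1$ by (C). If $A=\{v\}$, fix an injection in the common restriction to $C$. Every frame in $J$ contains an extension of it and is determined by the value of that extension at $v$. So $m\leq k$ by (K). In the transitive cases, (K) gives $a\leq k$, and all sets that we form have size $a^{\CO(1)}$.

\step{Running time} Let $o$ be the largest size of an orbit on $A$. Give a call the potential
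\[
\Phi=F(o)\,a^2m^2,\qquad\text{where }F(o)=2^{c(\log o)^2}\text{ and }c=2c_1+14.
\]
For $2\leq b\leq a$ we have $F(a/b)\leq F(a)\,b^{-c\log a}$. Again we show that the potentials of the direct recursive calls sum to at most $\Phi-1$.

In the intransitive case, the sum is at most $F(o)(|A_1|^2+|A_2|^2)m^2\leq\Phi-2$. In the transitive cases, $o=a$ and $\Phi\geq4$. For outcome (1), the final parts contain at most $b^{c_1\log a}m$ frames in total, so the sum is at most $\Phi\,b^{(2c_1-c)\log a}\leq\Phi/2$.

For outcome (2), the parts contain at most $am$ frames in total, and there are three kinds of calls.
\begin{itemize}
\item The calls on sets of light views have at most $a^6m$ frames in total and orbits of size at most $a/2$. They contribute at most $a^{12-c}\Phi\leq\Phi/4$.
\item The calls on the sets $P_y$ contribute at most $\Phi/4$, because
\[
\sum_P\sum_{y\text{ light}}|P_y|^2\leq\sum_P\frac{|P|}{4a^7}\cdot a^5|P|\leq\frac{m^2}{4}.
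\]
\item The calls in (c) have at most $am$ frames in total and orbits of size at most $a/2$. They contribute at most $a^{2-c}\Phi\leq\Phi/4$.
\end{itemize}

So the number of calls is bounded by the initial potential $\Phi_0\leq k^{\CO(\log k)}|V|^2|J|^2$. The same estimates show that every call handles only $\Phi_0^{\CO(1)}$ frames and views. Its group computations are polynomial in this number and in $|V|$. Each hypergraph in (b) has at most $4k^{12}$ vertices. The claimed bound now follows from Corollary~\ref{cor:hyperscaffold}.
\end{proof}

\section{Canonization of Objects}\label{sec:obj}

\begin{prob}\label{prob:obj}
\problem{\canObj}{$(\CX,\Lambda)$, where $\CX$ is an object over $V$ and $\Lambda$ is a labeling coset of $V$.}{A labeling coset $\canObj(\CX,\Lambda)$ satisfying (CL1) and (CL2).}
\end{prob}

\begin{theo}\label{theo:obj}
Let $n$ be the input size, and let $k\geq2$ be such that $\Lambda$ and all coset atoms of $\CX$ are $k$-bounded. Then Problem~\ref{prob:obj} can be solved in time $k^{\CO(\log k)}n^{\CO(1)}$ using string canonization on $k^{\CO(1)}$ positions, and hence in total time
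\[
2^{\polylog k}\,n^{\CO(1)}.
\]
In particular, all objects can be canonized in time $2^{\polylog|V|}n^{\CO(1)}$.
\end{theo}

\begin{proof}
By Lemma~\ref{lem:reduce}, it suffices to solve the instances $(J,\Lambda')$ described there. Those in which $J$ is a single atom are handled by Lemma~\ref{lem:few}. So let $J$ be a set of subcosets of $\Lambda$ with a common ordered group $\Theta$.

For $Y\in J$, the set $\{\lambda^{-1}\mid\lambda\in Y\}$ is a $\Theta$-frame on $[|V|]$. We have $\Theta\leq\Lambda^\ord$, and all labelings in $\Lambda$ assign the same preimage to an orbit of $\Lambda^\ord$. Hence (K) holds. Apply Lemma~\ref{lem:frame} with $C=\emptyset$ and $A=[|V|]$, and rename each frame to its labeling coset. This gives an object $\CS(J)$ over $V$ of width $k^{\CO(1)}$ and size $k^{\CO(\log k)}n^{\CO(1)}$, whose atoms are exactly the members of $J$.

By (SC), we have $\CS(J^\phi)=\CS(J)^\phi$ and $\aut(\CS(J))=\aut(J)$. Thus a canonical labeling of $(\CS(J),\Lambda')$ satisfies (CL1) and (CL2) for $(J,\Lambda')$. We compute one using Corollary~\ref{cor:narrow}. The total time follows from Theorem~\ref{theo:string}.
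\end{proof}

\begin{cor}\label{cor:atoms}
If $\Lambda$ is $k$-bounded and $\CX$ has $u$ coset atoms that are not, then Problem~\ref{prob:obj} can be solved in time
\[
2^{\polylog k}n^{\CO(1)}+u\cdot\min\{2^{\CO(k)},2^{\polylog|V|}\}\,n^{\CO(1)}.
\]
\end{cor}

\begin{proof}
Such an atom $Y$ enters the proof above only through the instance $(\{Y\},\Lambda)$. Solve it either by Lemma~\ref{lem:few} with $k=|V|$, or by the algorithm of \cite[Section 4]{SW19}, which canonizes a pair of labeling cosets in time $2^{\CO(k)}|V|^{\CO(1)}$ when one of them is $k$-bounded.
\end{proof}

\paragraph{Hypergraphs, Codes and Permutation Groups}
We use the encodings from \cite{SW19}. In the next statement, codes are meant in the usual sense, as sets of words over a fixed alphabet up to permutations of the positions.

\begin{cor}
Canonical labelings can be computed
\begin{enumerate}[(1)]
\item for hypergraphs $(V,H)$ with color classes of size at most $k$, in time $2^{\polylog k}(|V|+|H|)^{\CO(1)}$,
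\item for explicitly given codes with positions $V$ and $m$ codewords, in time $2^{\polylog|V|}m^{\CO(1)}$, and
\item for groups $\Delta\leq\sym(V)$ up to permutational isomorphism, in time $2^{\polylog|V|}|\Delta|^{\CO(1)}$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $\CX=H$, and let $\Lambda$ consist of the labelings that list the color classes in order. For (2), write a word as a set of pairs consisting of a position and a symbol, where the $i$-th symbol is a tuple of $i$ empty sets. For (3), write $\delta\in\Delta$ as $\{(v,v^\delta)\mid v\in V\}$. None of these objects has a coset atom.
\end{proof}

\paragraph{Isomorphism Testing}
Hajiaghayi and JafariRaviz \cite{HJ26} state the following result: given $G\leq\sym([N])$ and two strings, the coset of all elements of $G$ that map one string to the other can be computed in time $N^{\CO(\log N)}$. Their algorithm does not canonize, but it suffices for our reduction.

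\begin{cor}\label{cor:iso}
Given this result, isomorphism of two inputs as in Theorem~\ref{theo:obj} can be decided in time $k^{\CO(\log k)}n^{\CO(1)}$. In particular, hypergraph isomorphism can be decided in time $|V|^{\CO(\log|V|)}|H|^{\CO(1)}$.
\end{cor}

\begin{proof}
Run the algorithm of Theorem~\ref{theo:obj} on both inputs, keeping one common list of its queries. Compare each new query $(G,S)$ with the earlier queries for the same group. If $S$ lies in the orbit of one of them, reuse that representative. Otherwise declare $S$ to be the representative of its orbit. The answers are consistent with some global choice of representatives, so the two canonical forms are equal exactly if the inputs are isomorphic. The number of string isomorphism tests is at most quadratic in the number of queries.
\end{proof}

\section{Outlook and Open Questions}

Up to the degree of the polylogarithm, arbitrary objects can now be canonized as fast as graphs on the same ground set, with an overhead that is polynomial in their size. Three finer questions remain.

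The first is whether the second term in Corollary~\ref{cor:atoms} can be removed. Its core is the problem of finding a canonical image of a $k$-element set under an arbitrary group of degree $N$ in time $2^{\polylog k}N^{\CO(1)}$. We do not know how to do this.

The second concerns composition factors. For groups whose composition factors embed into $\sym(d)$, the results of \cite{SW19} and \cite{Neu22} suggest that hypergraph isomorphism might be decidable in time $|V|^{\polylog d}|H|^{\CO(1)}$. Our algorithm exploits small orbits but not small composition factors.

The third is whether graphs of treewidth $k$ can be canonized in time $2^{\polylog k}n^{\CO(1)}$. Theorem~\ref{theo:obj} merges the labeling cosets attached to a bag within this time, provided that the bag has size $2^{\polylog k}$. We do not know how to compute an isomorphism-invariant decomposition with such bags within the same bound.

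\end{document}
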